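\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\one}{\mathbf 1}
\newcommand{\op}{\mathrm{op}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\gK}{\mathfrak K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
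\newcommand{\cD}{\mathcal D}
\newcommand{\sh}{\mathsf h}
\newcommand{\rp}{\mathsf p}
\newcommand{\sD}{\mathsf D}
\newcommand{\sW}{\mathscr W_\hbar}

\title[Relative Entropy and Coulomb Interaction]{Quantum Relative Entropy and the Semiclassical Mean-Field Limit with Coulomb Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantum relative entropy estimate for the mean-field limit of mixed states in three dimensions. It covers Lipschitz potentials and the Coulomb potential of either sign, without cutoff. For tensorized data and $\hbar\ge N^{-1/2+\varepsilon}$, the relative entropy between the $N$-body state and the tensorized Hartree solution is bounded independently of $N$. For data with polynomial tails the bound is $C\log^3(e/\hbar)$. The earlier estimate of Guo, Liang and Wang requires a Lipschitz potential and has a constant exponential in $\hbar^{-2}$. We also obtain trace-norm convergence of the $k$-th marginal, at rate $k/N$ when $\hbar$ is fixed. As a consequence, we derive the three-dimensional Vlasov--Poisson equation from the $N$-body von Neumann equation on every finite time interval, whenever $\hbar\to0$ and $N\hbar^2\gg\log^4(1/\hbar)$. The proof combines a logarithmic Sobolev inequality, a Morawetz estimate for pair correlations, and a modified count of excitations.
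\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Coulomb $N$-Body Systems and Mean-Field Limits}

We study $N$ identical particles in $\R^3$ with Hamiltonian
\[
H_N=\sum_{j=1}^N\frac{|p_j|^2}{2}+\frac1{N-1}\sum_{1\le i<j\le N}V(x_i-x_j),\qquad p=-\ii\hbar\nabla .
\]
The main example is $V(x)=\pm|x|^{-1}$. A permutation-invariant density operator evolves by the von Neumann equation
\begin{equation}\label{eq:vN}
\ii\hbar\partial_t\Gamma^N_t=[H_N,\Gamma^N_t].
\end{equation}
For large $N$, its $k$-particle marginal $\Gamma_t^{N:k}$ should be close to $\gamma_t^{\otimes k}$, where $\gamma_t$ solves the Hartree equation
\begin{equation}\label{eq:H}
\ii\hbar\partial_t\gamma_t=[h_t,\gamma_t],\qquad h_t=\tfrac12|p|^2+\Phi_t,\qquad \Phi_t=V*\rho_t,\qquad \rho_t(x)=\gamma_t(x,x).
\end{equation}
We measure the error in trace norm and by the relative entropy $S(\Gamma,\Gamma')=\tr\Gamma(\log\Gamma-\log\Gamma')$.

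\subsubsection{Fixed $\hbar$ and large $N$}

For pure states the Coulomb case is well understood \cite{EY,RS,Pickl}, and the rate is $1/N$ \cite{CLeeS}. For mixed states, Anapolitanos \cite{Ana} and Liang and Wang \cite{LW} treat singular potentials by counting excitations in a purification. The trace-norm rate in \cite{LW} is $\sqrt{k/N}$. For bounded potentials, the rate $1/N$ is obtained in \cite{PPS}.

Guo, Liang and Wang \cite{GLW} brought the classical entropy method of Jabin and Wang \cite{JW} to this problem; see also \cite{AC} for Lindblad dynamics. Their main theorem is the estimate
\begin{equation}\label{eq:GLW}
S(\Gamma_t^N,\gamma_t^{\otimes N})\le C\big(S(\Gamma_0^N,\gamma_0^{\otimes N})+\log2\big).
\end{equation}
It assumes that $V\in W^{1,\infty}$ and that $\log\gamma_0$ has bounded commutators with Lipschitz functions and with the kinetic energy. The constant is of size $\exp(c\hbar^{-2})$.

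\subsubsection{Small $\hbar$}

When $\hbar\to0$ as well, the expected limit is the Vlasov equation
\begin{equation}\label{eq:V}
\partial_tf+\xi\cdot\nabla_qf-(\nabla V*\rho_f)\cdot\nabla_\xi f=0,\qquad\rho_f=\int f\dd\xi .
\end{equation}
For the Coulomb potential this is the Vlasov--Poisson equation. The fixed-$\hbar$ estimates above deteriorate at least exponentially in $1/\hbar$, so they only allow $\hbar$ to decrease logarithmically in $N$. Estimates uniform in $\hbar$ are known for Lipschitz or smoother forces, in weak topologies \cite{GMP,GPP,GP19,GLW}.

Less is known for singular forces. Golse and Paul \cite{GP22} treat the repulsive Coulomb potential for nearly monokinetic data. Chong, Lafleche and Saffirio \cite{CLS} treat fermions with $V=\pm|x|^{-a}$ and $N^{-1/2}\ll\hbar\lesssim N^{-1/3}$. They reach times of order one for $a<1/2$, while for $1/2\le a\le1$ they need a cutoff or a time interval that shrinks with $\hbar$. The joint limit with Coulomb interaction is listed as open in \cite{BP}.

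For classical particles, Duerinckx and Jabin \cite{DJ} recently settled the two-dimensional Coulomb case. Nam and Nguyen \cite{NN} reach all $a<1$ in three dimensions, with a vanishing noise. The classical three-dimensional Coulomb problem remains open.

\medskip

In this paper we bound the relative entropy for the Coulomb potential in the range $\hbar\ge N^{-1/2+\varepsilon}$. To our knowledge, the result also gives the first derivation of the three-dimensional Vlasov--Poisson equation from \eqref{eq:vN} without cutoff, for non-monokinetic data, on times of order one, and with $\hbar$ a negative power of $N$.

The proof has three ingredients. First, a logarithmic Sobolev inequality bounds the entropy by a weighted number of excitations of $\sqrt{\Gamma^N_t}$. This removes the need for commutator bounds on $\log\gamma_t$. Second, although the Coulomb force is not square integrable, its time integral creates only $O(\log^2(e/\hbar))$ excitations. We prove this by a Morawetz estimate. Third, a modified number operator transfers this two-body bound to the $N$-body dynamics.

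Several ideas come from earlier work. Square roots of density operators are used in \cite{Ana,CLS,CLS2,LW}. Counting functionals, and their correction by a pair function, are due to Pickl \cite{Pickl,PicklGP}; see also \cite{GMM}. The parity argument follows \cite{CLeeS}. The multiplier goes back to Morawetz \cite{Mor}. Dispersion is used for singular classical mean-field limits in \cite{DJ,NN}, and \cite{NN} uses Morawetz multipliers for that purpose.

\subsection{Organization of the Paper}

Section \ref{sec:main} states the results. Section \ref{sec:outline} deduces Theorem \ref{thm:main} from three propositions, which are proved in Sections \ref{sec:LSI}--\ref{sec:count}. Section \ref{sec:reg} concerns the regularity of the Hartree flow and the Vlasov limit. Section \ref{sec:smooth} treats regular potentials for all values of $\hbar$.

\section{Main Results}\label{sec:main}

Throughout, $N\ge2$, $0<\hbar\le1$, and
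\[
\ell:=\log(e/\hbar),\qquad\Lambda:=1+|x|^2+|p|^2 .
\]
We write $\norm\cdot_r$ for Schatten norms, $\norm\cdot_\op$ for operator norms, and $\norm\cdot$ for Hilbert space norms, including the Hilbert--Schmidt norm. To a Hilbert--Schmidt operator $u$ on $L^2(\R^3)$ we associate
\begin{equation}\label{eq:symbol}
v(q,\eta)=\hbar^{3/2}u\big(q+\tfrac{\hbar\eta}2,q-\tfrac{\hbar\eta}2\big),\qquad
\sW[u](q,\xi)=\frac1{(2\pi)^{3/2}}\int e^{-\ii\xi\cdot\eta}v(q,\eta)\dd\eta .
\end{equation}
Thus $\sW[u]$ is the Weyl symbol of $u$, normalized so that $\sW$ is unitary. We set
\[
\norm u_{\cH^s}^2=\norm v_{\cH^s}^2:=\sum_{|\alpha|+|\beta|\le s}\norm{\eta^\alpha\partial_q^\beta v}^2 .
\]
This is the squared $H^s(\R^6)$ norm of $\sW[u]$.

\subsection{Mean-Field Limit for Singular Interactions}

\begin{assumption}\label{as:V}
The potential $V$ is real, even and locally Lipschitz on $\R^3\setminus\{0\}$, with
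\[
|V(x)|\le C_1(1+|x|^{-1}),\qquad|\nabla V(x)|\le C_1(1+|x|^{-2}).
\]
\end{assumption}

This includes all even $V\in W^{1,\infty}$, the Yukawa potential, and $\pm|x|^{-a}$ for $0<a\le1$.

\begin{assumption}\label{as:g}
The solution of \eqref{eq:H} satisfies
\[
\norm{\Lambda\sqrt{\gamma_0}}+\sup_{0\le t\le T}\norm{\sqrt{\gamma_t}}_{\cH^3}\le C_2 .
\]
\end{assumption}

Theorem \ref{thm:reg} below derives Assumption \ref{as:g} from conditions on the initial data.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{as:V} and \ref{as:g} hold, and let $\Gamma_0^N=\gamma_0^{\otimes N}$. Let $\varepsilon>0$ and $\hbar\ge N^{-1/2+\varepsilon}$. There is a constant $C$, depending only on $C_1,C_2,T,\varepsilon$, such that the following hold for $t\in[0,T]$.
\begin{enumerate}[(i)]
\item If $\gamma_0$ is faithful and $-\log\gamma_0\le a+b\Lambda$ as quadratic forms, with $a,b\ge0$, then
\begin{equation}\label{eq:entropy}
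S(\Gamma_t^N,\gamma_t^{\otimes N})\le C\Big((1+a)\ell^2+\frac{b\,\ell^4}{\hbar}\Big).
\end{equation}
\item For every $1\le k\le N$,
\begin{equation}\label{eq:trace}
\norm{\Gamma_t^{N:k}-\gamma_t^{\otimes k}}_1\le C\Big(\frac{k\ell^2}N+\frac{\sqrt k\,\ell^4}{N\hbar}\Big).
\end{equation}
\end{enumerate}
Without any relation between $N$ and $\hbar$, one still has
\begin{equation}\label{eq:trace2}
\norm{\Gamma_t^{N:k}-\gamma_t^{\otimes k}}_1\le C\ell^2\sqrt{\frac k{N\hbar^2}} .
\end{equation}
\end{theorem}

\begin{remark}
For fixed $\hbar$, the entropy is bounded uniformly in $N$ and the marginals converge at rate $k/N$. Suppose next that $\gamma_0$ has polynomial tails, in the sense that $-\log\gamma_0\le C(\ell+\log\Lambda)$. Since $\log\Lambda\le2\ell+\hbar^2\Lambda$, we then get
\[
S(\Gamma_t^N,\gamma_t^{\otimes N})\le C\log^3(e/\hbar).
\]
The thermal state $e^{-\Lambda}/\tr e^{-\Lambda}$, which the commutator assumptions of \cite{GLW} exclude, gives the bound $C\ell^4/\hbar$. Part (i) needs some lower bound on $\gamma_0$, because the entropy relative to a pure state is zero or infinite. The trace-norm estimates need none.
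\end{remark}

\begin{remark}[What is not proved]
One would like convergence for the Coulomb potential uniformly in $\hbar\in(0,1]$. We do not prove this. In the limit $\hbar\to0$ at fixed $N$, it corresponds to the open classical problem mentioned above. Our restriction on $N\hbar^2$ comes from the terms that are cubic and quartic in the excitations, and we do not claim that the powers of $\ell$ are optimal. Unlike \eqref{eq:GLW}, Theorem \ref{thm:main} is limited to tensorized data on $\R^3$. As in \cite{GLW}, the states are permutation invariant and no Fermi statistics is imposed.
\end{remark}

\subsection{Semiclassical Regularity and the Vlasov--Poisson Limit}

We call $f\ge0$ a \emph{regular solution} of \eqref{eq:V} on $[0,T]$ if $\sqrt f\in C([0,T];H^4(\R^6))$ and $\sqrt f$ solves the same transport equation as $f$.

\begin{theorem}\label{thm:reg}
Let Assumption \ref{as:V} hold. Let $\gamma_0=\gamma_0^\hbar$ satisfy $\norm{\Lambda\sqrt{\gamma_0}}+\norm{\sqrt{\gamma_0}}_{\cH^3}\le R$.
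\begin{enumerate}[(i)]
\item For each fixed $\hbar$, Assumption \ref{as:g} holds for every $T$. It holds with $C_2$ independent of $\hbar$ for some $T=T_0(C_1,R)>0$.
\item Let $f$ be a regular solution of \eqref{eq:V} on $[0,T]$. Suppose that $\sW[\sqrt{\gamma_0}]\to\sqrt{f_0}$ in $H^3$ as $\hbar\to0$. Then $\sW[\sqrt{\gamma_t}]\to\sqrt{f_t}$ in $C([0,T];H^3)$. In particular, Assumption \ref{as:g} holds on $[0,T]$ uniformly for small $\hbar$.
\end{enumerate}
\end{theorem}

Local uniform regularity in other norms was proved in \cite{CLS}.

\begin{corollary}\label{cor:VP}
Let $V=\pm|x|^{-1}$, and let $f_0$ be a probability density with $\sqrt{f_0}\in C_c^\infty(\R^6)$. Let $f$ be the global solution of the Vlasov--Poisson equation with datum $f_0$. Assume that $\norm{\Lambda\sqrt{\gamma_0}}$ is bounded, that $\sW[\sqrt{\gamma_0}]\to\sqrt{f_0}$ in $H^3$, and that $\Gamma^N_0=\gamma_0^{\otimes N}$. If
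\[
\hbar\to0\qquad\text{and}\qquad N\hbar^2/\ell^4\to\infty,
\]
then for all $k\ge1$ and $t\ge0$ the Wigner function of $\Gamma_t^{N:k}$ converges to $f_t^{\otimes k}$ in $\mathscr S'(\R^{6k})$.
\end{corollary}

\begin{remark}[Examples of data]
Let $\mathrm{Op}^T$ be the Toeplitz quantization, normalized by $\mathrm{Op}^T(1)=1$, and let $\sigma=1+|q|^2+|\xi|^2$. Given $f_0$ as in the corollary, take
\[
\sqrt{\gamma_0}=c_\hbar\,\mathrm{Op}^T\big(\sqrt{f_0}+\hbar\sigma^{-3}\big),
\]
where $c_\hbar\sim(2\pi\hbar)^{3/2}$ makes $\tr\gamma_0=1$. The Weyl symbol of $\mathrm{Op}^T(g)$ is the convolution of $g$ with a Gaussian of variance $\hbar/2$, so the hypotheses of the corollary hold. Jensen's inequality in the Hermite basis gives $\mathrm{Op}^T(\sigma^{-3})\ge(\Lambda+3\hbar)^{-3}$. By operator monotonicity of the logarithm, $-\log\gamma_0\le C(\ell+\log\Lambda)$. For these data the entropy bound $C\ell^3$ therefore holds on every finite time interval.
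\end{remark}

\subsection{Regular Potentials: All Values of $\hbar$}

For regular potentials, neither the restriction on $\hbar$ nor tensorized data are needed. The next result follows by adding one commutator estimate to the argument of \cite{GLW}. It holds on $\R^d$ for any $d\ge1$.

\begin{theorem}\label{thm:smooth}
Let $V(x)=\int e^{\ii\xi\cdot x}\mu(\mathrm d\xi)$ be real and even, with $\int(1+|\xi|^2)|\mu|(\mathrm d\xi)<\infty$. Let $\gamma_0$ be faithful with finite entropy. Assume that
\begin{equation}\label{eq:modular}
\norm{\gamma_0^{\ii s}Z\gamma_0^{-\ii s}-Z}_\op\le C_3\hbar|s|\qquad(s\in\R)
\end{equation}
for each component $Z$ of $x$ and $p$. Then \eqref{eq:GLW} holds on $[0,T]$ for all permutation-invariant $\Gamma_0^N$, with $C$ depending only on $d,\mu,C_3,T$.
\end{theorem}

Condition \eqref{eq:modular} is the integrated form of $\norm{[\log\gamma_0,Z]}_\op\le C_3\hbar$. For data of bounded initial relative entropy, subadditivity and Pinsker's inequality give the trace-norm rate $\sqrt{k/N}$, uniformly in $\hbar\in(0,1]$. Under different hypotheses, \cite[Theorem 2]{GLW} gives the rate $(\log N)^{-1/4}$ in a Wasserstein distance.

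\section{Entropy and Excitations: Proof of Theorem \ref{thm:main}}\label{sec:outline}

In Sections \ref{sec:outline}--\ref{sec:count}, constants may depend on $C_1,C_2,T$, but never on $N$ or $\hbar$. We often omit the time variable.

\subsection{The Dynamics of Square Roots}

We identify Hilbert--Schmidt operators with their kernels in $\gK=L^2(\R^6)$, and write
\[
X=(x,y),\qquad\eta=\frac{x-y}\hbar,\qquad\br\eta=\sqrt{1+|\eta|^2},\qquad z=x_1-x_2,\qquad z'=y_1-y_2 .
\]
Physical observables act on the $x$ variables. Set $u=\sqrt{\gamma_t}\in\gK$ and $\Psi=\sqrt{\Gamma_t^N}\in\gK^{\otimes N}$. Then $\Psi$ is a symmetric unit vector, and $\tr(B\Gamma_t^N)=\br{\Psi,B\Psi}$. With $\sh u=\hbar^{-1}[h_t,u]$, the equations become
\begin{equation}\label{eq:lift}
\ii\partial_tu=\sh u,\qquad\ii\partial_t\Psi=\Big(\sum_j\sh_j+\frac1{N-1}\sum_{i<j}W_{ij}\Big)\Psi .
\end{equation}
Here $W$ is multiplication by
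\[
W(X_1,X_2)=\frac{\widetilde V(x_1,x_2)-\widetilde V(y_1,y_2)}\hbar,
\]
where
\[
\widetilde V(x_1,x_2)=V(x_1-x_2)-\Phi(x_1)-\Phi(x_2)+\int\Phi\rho .
\]
Let $P$ be the orthogonal projection onto $u$ in $\gK$, let $Q=1-P$, and let $\cN=\sum_jQ_j$ be the number of excitations. Both marginals of $|u|^2$ equal $\rho$, so
\begin{equation}\label{eq:center}
P_j\widetilde VP_j=0,\qquad P_jWP_j=0\qquad(j=1,2).
\end{equation}
For a symmetric vector $\psi$, counting subsets gives
\begin{equation}\label{eq:QQ}
\norm{Q_1\cdots Q_m\psi}\le\norm{(\cN/N)^{m/2}\psi}.
\end{equation}

\begin{lemma}\label{lem:hartree}
The following hold on $[0,T]$.
\begin{enumerate}[(a)]
\item Both marginals of $\br\eta^2|u|^2$ are bounded in $L^1\cap L^\infty(\R^3)$, and $\norm\Phi_{W^{2,\infty}}\le C$.
\item $\norm{Zu}\le C$ for every monomial $Z$ of degree at most two in $x,p$. Moreover, $\norm{\br\eta^2u}+\norm{\br\eta pu}\le C$.
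\item If $-\log\gamma_0\le a+b\Lambda$, then $-\log\gamma_t\le a+Cb\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the map $x\mapsto\hbar^{3/2}u(x,x-\hbar\,\cdot)$, with values in $L^2_\eta$. Its $x$-derivatives correspond to $q$-derivatives of $v$. The embedding $H^2(\R^3;L^2_\eta)\subset L^\infty(\R^3;L^2_\eta)$ bounds the $x$-marginal of $\br\eta^2|u|^2$, and also bounds $\nabla\rho$ in $L^1\cap L^\infty$. The $y$-marginal is the same because $u=u^*$. Since $V,\nabla V\in L^1+L^\infty$, this proves (a).

By (a), $\hbar^{-1}[h_t,Z]$ is a combination of monomials of degree at most two, with bounded functions as coefficients. Gronwall's lemma and the standard bound $\norm{Zu_0}\le C\norm{\Lambda u_0}$ give the first part of (b). For the second part, integration by parts gives
\[
\norm{|\eta|pu}^2\le\norm{|p|^2u}\,\norm{|\eta|^2u}+C\norm{pu}\,\norm{\eta u}.
\]

Finally, $\pm\ii\hbar^{-1}[h_t,\Lambda]\le C\Lambda$. The propagator $U_t$ of $h_t/\hbar$ therefore satisfies $U_t\Lambda U_t^*\le C\Lambda$, which gives (c).
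\end{proof}

\subsection{A Logarithmic Sobolev Inequality}

The first proposition is independent of the dynamics.

\begin{proposition}\label{prop:LSI}
Let $\gamma$ be a faithful density operator on a separable Hilbert space, and let $\Gamma$ be a density operator on its $N$-fold tensor power. Define $Q$ from $u=\sqrt\gamma$ as above. Then
\[
S(\Gamma,\gamma^{\otimes N})\le\sum_{j=1}^N\big\|(2-\log\gamma)_j^{1/2}\,Q_j\sqrt\Gamma\big\|^2 .
\]
\end{proposition}

For related tensorized inequalities in finite dimension, see \cite{TPK,DGOYZ}. The proof is in Section \ref{sec:LSI}.

\subsection{The Pair Function}

Fix a smooth radial function $0\le\zeta\le1$ that vanishes on $|x|\le1$ and equals one on $|x|\ge2$. For $0<\delta\le1$, the bounded potential $V^\delta=\zeta(\cdot/\delta)V$ satisfies Assumption \ref{as:V} uniformly in $\delta$. Define $W^\delta$ like $W$, with $V^\delta$ and $V^\delta*\rho$ in place of $V$ and $\Phi$. It also satisfies \eqref{eq:center}. These cutoffs are used only inside the proof.

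Given $\lambda\ge1$, define $\omega_t\in\gK\otimes\gK$ by
\begin{equation}\label{eq:omega}
\partial_t\omega=-\ii(\sh_1+\sh_2)\omega-\lambda\omega+2\ii F,\qquad\omega_0=0,\qquad F:=W^{\hbar^2}(u\otimes u).
\end{equation}
By \eqref{eq:center}, both $F$ and $\omega$ are symmetric and lie in the range of $Q\otimes Q$. For such a two-particle function, $\norm\omega_\op$ denotes the norm of the integral operator on $\gK$ with kernel $\omega(X_1,X_2)$. Derivatives in $z$ and $z'$ are taken at fixed $x_1+x_2$ and $y_1+y_2$.

\begin{proposition}\label{prop:pair}
On $[0,T]$,
\[
\norm\omega_\op\le\frac C\lambda,\qquad\norm\omega+\norm{\hbar\nabla_z\omega}+\norm{\hbar\nabla_{z'}\omega}\le C_\lambda\,\ell ,
\]
where $C$ does not depend on $\lambda$.
\end{proposition}

The proof is in Section \ref{sec:pair}.

\subsection{The Number of Excitations}

Let $\Psi^{\rm odd}$ be the component of $\Psi$ on which $\cN$ is odd, and set
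\[
M:=N\hbar^2/\ell^2 .
\]

\begin{proposition}\label{prop:count}
Let $\Psi_0=u_0^{\otimes N}$. For all $N$ and $\hbar$, all integers $j\ge1$, and $t\in[0,T]$,
\[
\norm{\min(\cN,M)^j\Psi_t}\le C_j\ell^{2j},\qquad
\norm{\Psi_t^{\rm odd}}\le\frac C{\hbar\sqrt N}\int_0^t\norm{(\cN+1)^{3/2}\Psi_s}\dd s .
\]
\end{proposition}

The proof is in Section \ref{sec:count}.

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
\textbf{Step 1: moments.}
Assume $\hbar\ge N^{-1/2+\varepsilon}$. Then $\ell^2/M\le C_\varepsilon N^{-\varepsilon}$. Since $\cN\le N$, Proposition \ref{prop:count} and Markov's inequality give
\[
\norm{\cN^m\Psi}\le C_m\ell^{2m}+N^mC_j(\ell^2/M)^j .
\]
Choosing $j\ge m/\varepsilon$, we obtain $\norm{\cN^m\Psi}\le C\ell^{2m}$ for $m=1,2$. By interpolation and \eqref{eq:QQ},
\begin{equation}\label{eq:small}
\norm{Q_1\Psi}^2+\norm{Q_1Q_2\Psi}\le\frac{C\ell^2}N,\qquad\norm{\Psi^{\rm odd}}\le\frac{C\ell^3}{\hbar\sqrt N}.
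\end{equation}
Write $\Psi^{(n)}=\one_{\cN=n}\Psi$. One of the numbers $n-1$, $n$ is odd, so
\begin{equation}\label{eq:parity}
\sum_n\sqrt n\,\norm{\Psi^{(n-1)}}\norm{\Psi^{(n)}}\le2\norm{\Psi^{\rm odd}}\norm{(\cN+1)^{1/2}\Psi}\le\frac{C\ell^4}{\hbar\sqrt N}.
\end{equation}

\medskip\noindent\textbf{Step 2: trace norm.}
Let $B$ be a self-adjoint $k$-body observable with $\norm B_\op\le1$, and put $B'=B-\tr(B\gamma^{\otimes k})$. Let $\Pi_0,\Pi_1,\Pi_2$ project onto zero, exactly one, and at least two excitations among the first $k$ particles. Then $\Pi_0B'\Pi_0=0$, and
\[
\br{\Psi,B'\Psi}=\br{(1-\Pi_0)\Psi,B'(1-\Pi_0)\Psi}+2\re\br{\Psi,\Pi_0B'(\Pi_1+\Pi_2)\Psi}.
\]
We have $\norm{(1-\Pi_0)\Psi}^2\le k\norm{Q_1\Psi}^2$ and $\norm{\Pi_2\Psi}\le k\norm{Q_1Q_2\Psi}$. The operator $\Pi_0B'\Pi_1$ lowers $\cN$ by one, and $\norm{\Pi_1\Psi^{(n)}}\le\sqrt{kn/N}\norm{\Psi^{(n)}}$. Thus \eqref{eq:small} and \eqref{eq:parity} give \eqref{eq:trace}.

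For arbitrary $N$ and $\hbar$, the same identity gives $|\br{\Psi,B'\Psi}|\le C\sqrt k\norm{Q_1\Psi}$. Since $M\le N$, we have $\cN/N\le\min(\cN,M)/M$. Hence $\norm{Q_1\Psi}^2\le C\ell^2/M$, which proves \eqref{eq:trace2}.

\medskip\noindent\textbf{Step 3: energy of the excitations.}
Put $\cK_p=N\norm{p_1Q_1\Psi}^2$ and $\cK_x=N\norm{x_1Q_1\Psi}^2$. These are finite by the usual propagation of second moments. We claim that
\begin{equation}\label{eq:kin}
\cK_p+\cK_x\le C\ell^4/\hbar .
\end{equation}
Let $B$ be one of $h_t$, $|x|^2$, $x\cdot p+p\cdot x$, so that $\norm{Bu}\le C$. Define $\cD(B)=N\tr\big(B(\Gamma^{N:1}-\gamma)\big)$. Inserting $1=P_1+Q_1$ on both sides of $B_1$ gives
\[
\cD(B)=N\br{Q_1\Psi,(B_1-\tr B\gamma)Q_1\Psi}+2N\re\br{\Psi,P_1B_1Q_1\Psi}.
\]
Since $\norm{PB}_\op=\norm{Bu}$, estimates \eqref{eq:QQ}, \eqref{eq:small} and \eqref{eq:parity} yield
\begin{equation}\label{eq:DB}
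\big|\cD(B)-N\br{Q_1\Psi,B_1Q_1\Psi}\big|\le C\ell^4/\hbar .
\end{equation}

The energy per particle $N^{-1}\tr(H_N\Gamma^N_t)$ and the Hartree energy $\frac12\tr(|p|^2\gamma_t)+\frac12\int\Phi_t\rho_t$ are both conserved, and they agree at $t=0$. Their equality reads
\[
\cD(h_t)=-\tfrac N2\br{\Psi,\widetilde V_{12}\Psi}.
\]
Insert $P+Q$ on both sides of $\widetilde V$, in both variables. By \eqref{eq:center}, each nonzero term contains at least two factors $Q$. Lemma \ref{lem:hartree}(a) gives $\norm{\widetilde VP_j}_\op\le C$. By \eqref{eq:small}, the terms containing a factor $P$ therefore contribute at most $C\ell^2$. By Hardy's inequality and $N\hbar^2\ge1$, the remaining term is at most
\[
CN\norm{Q_1Q_2\Psi}\big(\norm{Q_1Q_2\Psi}+\hbar^{-1}\norm{p_1Q_1\Psi}\big)\le C\ell^4+C\ell^2\cK_p^{1/2}.
\]
Since $\Phi$ is bounded, \eqref{eq:DB} gives $\cK_p\le C\ell^4/\hbar+C\ell^2\cK_p^{1/2}$. Hence $\cK_p\le C\ell^4/\hbar$.

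Next, $\cD(|x|^2)$ vanishes at $t=0$ and has derivative $\cD(x\cdot p+p\cdot x)$. Two applications of \eqref{eq:DB} give
\[
\cK_x(t)\le C\ell^4/\hbar+\int_0^t(\cK_x+\cK_p)\dd s .
\]
Gronwall's lemma proves \eqref{eq:kin}.

\medskip\noindent\textbf{Step 4: entropy.}
By Proposition \ref{prop:LSI} and Lemma \ref{lem:hartree}(c),
\[
S(\Gamma_t^N,\gamma_t^{\otimes N})\le(2+a+Cb)N\norm{Q_1\Psi}^2+Cb(\cK_x+\cK_p).
\]
Now \eqref{eq:small} and \eqref{eq:kin} give \eqref{eq:entropy}.
\end{proof}

\section{Logarithmic Sobolev Inequality: Proof of Proposition \ref{prop:LSI}}\label{sec:LSI}

We use two known facts. For $1<r\le2$, the Ball--Carlen--Lieb inequality \cite{BCL} implies
\begin{equation}\label{eq:BCL}
\norm{A+B}_r^2+\norm{A-B}_r^2\ge2\norm A_r^2+2(r-1)\norm B_r^2 .
\end{equation}
Also, the sandwiched R\'enyi divergence
\[
\widetilde D_\alpha(\Gamma,\sigma)=\frac1{\alpha-1}\log\tr\big(\sigma^{\frac{1-\alpha}{2\alpha}}\Gamma\sigma^{\frac{1-\alpha}{2\alpha}}\big)^\alpha
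\]
tends to $S(\Gamma,\sigma)$ as $\alpha\uparrow1$, in any dimension \cite{BST}. Step 1 below is a case of the martingale convexity inequality of Ricard and Xu \cite{RX}; we include its short proof.

\begin{proof}
Let $\sigma=\gamma^{\otimes N}$, $\Psi=\sqrt\Gamma$, $1<r<2$, and $\beta=\frac1r-\frac12$.

\medskip\noindent\textbf{Step 1.}
We claim that every Hilbert--Schmidt operator $\Xi$ satisfies
\begin{equation}\label{eq:mart}
\norm{\sigma^\beta\Xi}_r^2\ge\norm{\sigma^\beta P_j\Xi}_r^2+(r-1)\norm{\sigma^\beta Q_j\Xi}_r^2 .
\end{equation}
All terms are finite by H\"older's inequality. Take $j=1$, $A=\sigma^\beta P_1\Xi$ and $B=\sigma^\beta Q_1\Xi$. Then $A=\gamma^{1/r}\otimes\chi$ for some $\chi$. Choose $\chi'$ of unit norm in the dual Schatten class with $\tr\chi'\chi=\norm\chi_r$. The operator $J=\gamma^{1-1/r}\otimes\chi'$ has unit dual norm, and $\tr JA=\norm A_r$. Moreover $\tr JB=0$, because $J\sigma^\beta$ is the tensor product of $\sqrt\gamma$ with a Hilbert--Schmidt operator.

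It follows that $\norm{A+sB}_r\ge\norm A_r$ for all real $s$. By \eqref{eq:BCL}, the function $s\mapsto\norm{A+sB}_r^2-(r-1)s^2\norm B_r^2$ is convex. Its right derivative at $0$ is nonnegative, so its value at $1$ is at least its value at $0$. This is \eqref{eq:mart}.

\medskip\noindent\textbf{Step 2.}
For $I\subset\{1,\dots,N\}$, write
\[
\Psi_I=\prod_{j\in I}Q_j\prod_{j\notin I}P_j\,\Psi=\psi_I\otimes u^{\otimes I^c}.
\]
Apply \eqref{eq:mart} in each variable, and use $\norm{\gamma^{1/r}}_r=1$ and $\norm\cdot_r\ge\norm\cdot_2$. This gives
\[
\norm{\sigma^\beta\Psi}_r^2\ge\sum_I(r-1)^{|I|}\norm{(\gamma^{\otimes I})^\beta\psi_I}^2 .
\]
For numbers $t_j\in[0,1]$ we have $\prod t_j\ge1-\sum(1-t_j)$. Since $2-r=2\beta r$ and $1-\gamma^{2\beta}\le-2\beta\log\gamma$, it follows that
\[
(r-1)^{|I|}(\gamma^{\otimes I})^{2\beta}\ge1-2\beta\sum_{j\in I}(2-\log\gamma)_j .
\]
Let $\mathcal G$ be the right-hand side in the proposition, which we may assume finite. The operator $(\log\gamma)_j$ commutes with the projections on the other variables. Summing over $I$ therefore yields
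\[
\exp\big(-2\beta\widetilde D_{r/2}(\Gamma,\sigma)\big)=\norm{\sigma^\beta\Psi}_r^2\ge1-2\beta\mathcal G .
\]
Take logarithms, divide by $-2\beta$, and let $r\uparrow2$.
\end{proof}

\section{Morawetz Estimate: Proof of Proposition \ref{prop:pair}}\label{sec:pair}

We begin with bounds on the interaction. They are uniform in $0\le\delta\le1$, where $W^0=W$.

\begin{lemma}\label{lem:W}
We have
\begin{align}
|W^\delta|&\le C\br{\eta_1}\br{\eta_2}\big(1+|z|^{-1}|z'|^{-1}\big),\label{eq:W1}\\
|W^\delta|&\le C\hbar^{-1}\big(1+|z|^{-1}+|z'|^{-1}\big),\qquad|\hbar\nabla_zW^\delta|\le C(1+|z|^{-2}).\label{eq:W2}
\end{align}
Moreover:
\begin{enumerate}[(a)]
\item $\norm{W^\delta P_j}_\op\le C/\hbar$ for $j=1,2$.
\item The integral operator with kernel $|W^\delta(X_1,X_2)u(X_1)u(X_2)|$ has norm at most $C$.
\item $\norm{W^\delta(u\otimes u)-F}\le C$ for $\delta\le\hbar^2$.
\end{enumerate}
\end{lemma}

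\begin{proof}
Suppose $|z|\le|z'|$. Join $z'$ radially to the sphere of radius $|z|$, and then to $z$ along an arc of length at most $\pi|z|\,|z-z'|/|z'|$. Integrating $\nabla V^\delta$ along this path gives
\[
|V^\delta(z)-V^\delta(z')|\le C|z-z'|\big(1+|z|^{-1}|z'|^{-1}\big).
\]
Since $z-z'=\hbar(\eta_1-\eta_2)$ and $V^\delta*\rho$ is bounded and Lipschitz, \eqref{eq:W1} follows. The bounds \eqref{eq:W2} follow directly from Assumption \ref{as:V}.

Let $m=1+|z|^{-2}+|z'|^{-2}$ and $\tilde u=\br\eta|u|$. By Lemma \ref{lem:hartree}(a), $\int m\,\tilde u(X_2)^2\dd X_2\le C$ uniformly in $X_1$. Together with \eqref{eq:W2}, this gives (a). For (b), use \eqref{eq:W1} and
\begin{multline*}
\iint|g_1(X_1)g_2(X_2)|\,m\,\tilde u(X_1)\tilde u(X_2)\\
\le\Big(\iint|g_1(X_1)|^2m\,\tilde u(X_2)^2\Big)^{1/2}\Big(\iint|g_2(X_2)|^2m\,\tilde u(X_1)^2\Big)^{1/2}\le C\norm{g_1}\norm{g_2}.
\end{multline*}
For (c), put $V'=V^\delta-V^{\hbar^2}$. The difference in (c) equals $\hbar^{-1}(Q\otimes Q)(V'(z)-V'(z'))(u\otimes u)$. Since $V'$ is supported in $|z|\le2\hbar^2$, we have $\norm{V'}_{L^2}\le C\hbar$. The claim follows because $\rho$ is bounded.
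\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
The tensor square of a unitary on $\gK$ preserves $\norm\cdot_\op$. Duhamel's formula and Lemma \ref{lem:W}(b) therefore give $\norm\omega_\op\le C/\lambda$. In the rest of the proof, constants may depend on $\lambda$.

Equation \eqref{eq:omega} is invariant under exchanging $x_j\leftrightarrow y_j$ and taking complex conjugates. So it suffices to estimate $\omega$ and $\rp\omega$, where $\rp=-\ii\hbar\nabla_z$. We have
\[
\sh_1+\sh_2=\hbar^{-1}(|\rp|^2+\mathcal U)+\sh',\qquad\mathcal U=\Phi(x_1)+\Phi(x_2),
\]
where $\sh'$ commutes with $z$ and $\rp$, and $|\nabla_z\mathcal U|\le C$. The source $F$ is in $L^\infty_tH^1(\R^{12})$, so $\omega\in C_tH^1$. The identities below are justified by approximating $F$ by $H^2$ functions. Define the finite quantities
\begin{align*}
E^2&=\sup_{t\le T}\big(\norm\omega^2+\norm{\rp\omega}^2\big),\\
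Y^2&=\sup_{r\ge\hbar^2}\int_0^T\Big(\frac1r\norm{\one_{|z|\le r}\rp\omega}^2+\frac{\hbar^2}{r^3}\norm{\one_{|z|\le r}\omega}^2\Big)\dd t .
\end{align*}
Define also the nonnegative functions and the integral
\[
\mathsf R=|\rp\omega|+\Big(\frac1{\br{\eta_1}}+\frac\hbar{|z|}\Big)|\omega|,\qquad\mathsf F=\br{\eta_1}|F|+|\rp F|,\qquad I=\int_0^T\!\!\int\mathsf R\,\mathsf F .
\]

\medskip\noindent\textbf{Step 1: $E^2+Y^2\le CI$.}
From \eqref{eq:omega},
\[
\ddt\big(\norm\omega^2+\norm{\rp\omega}^2\big)\le C\norm\omega\norm{\rp\omega}+4\int\big(|\omega||F|+|\rp\omega||\rp F|\big).
\]
The last integrand is at most $\mathsf R\mathsf F$, so Gronwall's lemma gives $E^2\le CI$.

Let $m_r(z)=\sqrt{r^2+|z|^2}$ and $A_r=\frac12(\nabla m_r\cdot\rp+\rp\cdot\nabla m_r)$. In three dimensions,
\[
|\nabla m_r|\le1,\qquad0\le\Delta m_r\le\frac3{|z|},\qquad\nabla^2m_r\ge\frac{r^2}{m_r^3},\qquad-\Delta^2m_r=\frac{15r^4}{m_r^7}.
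\]
In particular, $|\br{\omega,A_r\omega}|\le E^2$ and $|A_r\omega|\le2\mathsf R$. The Morawetz identity is
\begin{align*}
\ddt\br{\omega,A_r\omega}={}&2\br{\rp\omega,\nabla^2m_r\,\rp\omega}-\frac{\hbar^2}2\br{\omega,(\Delta^2m_r)\omega}-\br{\omega,(\nabla m_r\cdot\nabla_z\mathcal U)\omega}\\
&-2\lambda\br{\omega,A_r\omega}+2\re\br{A_r\omega,2\ii F}.
\end{align*}
The first two terms on the right are nonnegative and control the integrand of $Y^2$. Integration in time gives $Y^2\le C(E^2+I)\le CI$.

\medskip\noindent\textbf{Step 2: bounds on $\mathsf R$.}
Let $\mathcal S_r=\{r/2<|z|\le r\}$ with $r\ge\hbar^2$. We claim that
\begin{equation}\label{eq:R}
\norm{\mathsf R}\le CE,\qquad\int_0^T\norm{\one_{\mathcal S_r}\mathsf R}^2\dd t\le CrY^2 .
\end{equation}
The first bound is Hardy's inequality. In the second, the terms $|\rp\omega|$ and $\hbar|\omega|/|z|$ are controlled by the definition of $Y$.

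For the remaining term, fix $x_1+x_2$ and $y_1$. Then $\eta_1=(z-z_0)/(2\hbar)$ for some point $z_0$. Let $\chi_r(z)$ be a cutoff equal to one on $|z|\le r$, supported in $|z|\le2r$, with $|\nabla\chi_r|\le C/r$. Hardy's inequality centered at $z_0$ gives
\[
\big\||\eta_1|^{-1}\chi_r\omega\big\|\le4\norm{\rp(\chi_r\omega)}\le4\norm{\one_{|z|\le2r}\rp\omega}+\frac{C\hbar}r\norm{\one_{|z|\le2r}\omega}.
\]
This proves \eqref{eq:R}.

\medskip\noindent\textbf{Step 3: bounds on $\mathsf F$.}
Set
\[
G=\br{\eta_1}\br{\eta_2}\big(\br{\eta_1}|u\otimes u|+|pu\otimes u|+|u\otimes pu|\big).
\]
Each summand is the product of $\br\eta|u|$ in one variable and a function with bounded $L^2$ norm in the other. Lemma \ref{lem:hartree} thus gives, for all $r>0$,
\[
\norm G\le C,\qquad\norm{\one_{|z|\le r}G}^2\le Cr^3,\qquad\norm{\one_{|z'|\le r}|z'|^{-1}G}^2\le Cr .
\]
Splitting according to $|z'|\le r$ or $|z'|>r$, we deduce
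\[
\norm{\one_{|z|\le r}|z'|^{-1}G}^2\le Cr,\qquad\norm{|z'|^{-1}G}\le C .
\]
By \eqref{eq:W1} and \eqref{eq:W2}, we have $\mathsf F\le C(1+|z|^{-2}+|z|^{-1}|z'|^{-1})G$. On $|z|\le\hbar^2$ the function $V^{\hbar^2}(z)$ vanishes, so there $\mathsf F\le C\hbar^{-1}(1+|z'|^{-1})G$. Consequently,
\begin{equation}\label{eq:F}
\norm{\one_{\mathcal S_r}\mathsf F}\le Cr^{-1/2}\quad(r\le2),\qquad\norm{\one_{|z|\le\hbar^2}\mathsf F}+\norm{\one_{|z|>1}\mathsf F}\le C .
\end{equation}

\medskip\noindent\textbf{Step 4.}
At most $C\ell$ dyadic shells $\mathcal S_r$ with $\hbar^2\le r\le2$ are needed to cover $\hbar^2<|z|\le1$. By \eqref{eq:R} and \eqref{eq:F}, each contributes at most $CY$ to $I$, and the remaining region contributes at most $CE$. Step 1 now gives $E^2+Y^2\le C\ell(E+Y)$. Hence $E+Y\le C\ell$.
\end{proof}

\section{Counting Excitations: Proof of Proposition \ref{prop:count}}\label{sec:count}

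Let $Z$ act on the symmetric subspace of $\gK^{\otimes N}$. We write $Z=O(g)$ if $Z$ changes $\cN$ by at most three and $\norm{Z\one_{\cN=n}}_\op\le Cg(n)$ for all $n$. Put $\nu=n+3$.

A \emph{block} of an operator $Z$ on $\gK^{\otimes m}$ is an operator $\Pi Z\Pi'$, where $\Pi$ and $\Pi'$ are tensor products of $P$'s and $Q$'s. Its \emph{degree} is the total number of factors $Q$. For symmetric $\varphi$ in the range of $Q\otimes Q$, define
\[
\cA(\varphi)=\frac1{N-1}\sum_{i<j}\big(|\varphi\rangle\langle u\otimes u|\big)_{ij}.
\]

\begin{lemma}\label{lem:blocks}
\begin{enumerate}[(a)]
\item Let $Z$ be a block of degree $s$ on $\gK^{\otimes m}$, with $m\le3$. The sum of $Z_{i_1\dots i_m}$ over distinct indices is $O\big(\norm Z_\op N^m(\nu/N)^{s/2}\big)$.
\item Both $\cA(\varphi)$ and $\cA(\varphi)^*$ are $O\big(\nu\norm\varphi_\op+\sqrt\nu\,\norm\varphi\big)$.
\end{enumerate}
\end{lemma}

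Bounds of type (b) are familiar from Bogoliubov theory; see \cite{NNS}. It is essential here that the coefficient of $\nu$ is the operator norm.

\begin{proof}
Between symmetric vectors, all summands in (a) have the same matrix element. Apply \eqref{eq:QQ} on both sides.

For (b), second quantization gives $\cA(\varphi)=\frac1{2(N-1)}A^*a(u)^2$, where $A^*=\iint\varphi(X_1,X_2)a^*_{X_1}a^*_{X_2}$. On $N$-particle states, $\norm{a(u)^2}_\op\le N$. The canonical commutation relations give
\[
[A,A^*]=2\norm\varphi^2+4\,\mathrm d\Gamma(\varphi\varphi^*)\le2\norm\varphi^2+4\norm\varphi_\op^2\,\cN .
\]
Let $c_n=\norm{A^*\one_{\cN=n}}_\op$, with $c_{-1}=c_{-2}=0$. Then $c_n^2\le c_{n-2}^2+2\norm\varphi^2+4n\norm\varphi_\op^2$. By induction, $c_n^2\le(n+2)\norm\varphi^2+(n+2)^2\norm\varphi_\op^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
\textbf{Step 1: reduction to bounded operators.}
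Replace $W$ by $W^\delta$ in \eqref{eq:lift}, with $0<\delta\le\hbar^2$, keeping $\sh$ and $u$ unchanged. The original solution is bounded in $H^1$ by energy conservation. By Duhamel's formula, Hardy's inequality and dominated convergence, the new solution converges to it in norm as $\delta\to0$. Since $\cN$ is bounded, it suffices to prove estimates uniform in $\delta$. From now on we write $W$ for $W^\delta$.

Let $K=W(u\otimes u)$. Lemma \ref{lem:W} gives $\norm K\le C/\hbar$, $\norm K_\op\le C$ and $\norm{K-F}\le C$. By \eqref{eq:W2}, Hardy's inequality in $z$ and in $z'$, and Proposition \ref{prop:pair},
\begin{equation}\label{eq:Womega}
\norm{W\omega}+\sup_{X_3}\norm{W(X_1,X_3)\,\omega(X_1,X_2)}_{L^2(\mathrm dX_1\mathrm dX_2)}\le\frac{C\ell}{\hbar^2}.
\end{equation}

Pass to the interaction picture of $\sh$, which preserves these operator and vector norms. Then $u$, $P$, $Q$ and $\cN$ are constant, and
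\[
\ii\partial_t\Psi=H\Psi,\qquad H=\frac1{N-1}\sum_{i<j}W_{ij},\qquad\partial_t\omega=2\ii K+\varrho .
\]
Here $\varrho=2\ii(F-K)-\lambda\omega$ satisfies $\norm\varrho\le C\ell$ and $\norm\varrho_\op\le C$. Let $\sD=\partial_t+\ii[H,\cdot\,]$, which obeys the Leibniz rule.

\medskip\noindent\textbf{Step 2: the modified number operator.}
For a large constant $L_0$, put $L=L_0\ell^2$ and
\[
\cM=\cN+L+\mathcal B,\qquad\mathcal B=\cA(\omega)+\cA(\omega)^*+\frac N{4(N-1)}\norm\omega^2 .
\]
By Lemma \ref{lem:blocks}(b) and Proposition \ref{prop:pair}, we can choose first $\lambda$ and then $L_0$ so large that
\begin{equation}\label{eq:Bsmall}
\norm{\mathcal B\one_{\cN=n}}_\op\le\tfrac1{28}(n+L).
\end{equation}
The main claim is
\begin{equation}\label{eq:DM}
\sD\cM=O(g),\qquad g(n):=(n+L)\Big(1+\frac{n+L}M\Big).
\end{equation}
In proving it we use
\[
\frac\ell{\hbar\sqrt N}=M^{-1/2},\qquad\frac\ell{N\hbar^2}\le M^{-1},\qquad M^{-1/2}\nu^{3/2}\le\nu+\frac{\nu^2}M\le Cg(n).
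\]

By \eqref{eq:center}, the only blocks of $W$ that change $\cN$ are $|K\rangle\langle u\otimes u|$, its adjoint, and the blocks of degree three. Let $H_3$ be the contribution of the degree-three blocks to $H$. Lemmas \ref{lem:W}(a) and \ref{lem:blocks}(a) give
\begin{equation}\label{eq:H3}
H_3=O\big(\hbar^{-1}N^{-1/2}\nu^{3/2}\big).
\end{equation}
Thus $\ii[H,\cN]=-2\ii\cA(K)+2\ii\cA(K)^*+O(g)$. The two explicit terms are cancelled by the time derivative of $\cA(\omega)+\cA(\omega)^*$:
\[
\ii[H,\cN]+\partial_t\big(\cA(\omega)+\cA(\omega)^*\big)=\cA(\varrho)+\cA(\varrho)^*+O(g)=O(g).
\]
Moreover, $\partial_t\norm\omega^2=-4\re(\ii\br{K,\omega})+O(\ell^2)$. Therefore \eqref{eq:DM} follows from
\begin{equation}\label{eq:comm}
[H,\cA(\omega)]=\frac N{2(N-1)}\br{K,\omega}+O(g).
\end{equation}

\medskip\noindent\textbf{Step 3: proof of \eqref{eq:comm}.}
With $\Omega=|\omega\rangle\langle u\otimes u|$, we have
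\[
[H,\cA(\omega)]=\frac1{(N-1)^2}\sum_{i<j}[W,\Omega]_{ij}+\frac1{(N-1)^2}\sum_{i,j,l\ \rm distinct}[W_{il},\Omega_{ij}].
\]

\emph{Two-body terms.} Here $[W,\Omega]=|W\omega\rangle\langle u\otimes u|-|\omega\rangle\langle K|$. A block $Z$ of degree $s$ contributes $O(\norm Z_\op(\nu/N)^{s/2})$.
\begin{itemize}
\item The block of degree zero is $\br{K,\omega}P\otimes P$. On $\cN=n$ it contributes
\[
\br{K,\omega}\frac{(N-n)(N-n-1)}{2(N-1)^2}=\frac N{2(N-1)}\br{K,\omega}+O\Big(\frac{\ell n}{\hbar N}\Big).
\]
\item The blocks of degree one have norm at most $C\ell/\hbar$, by Lemma \ref{lem:W}(a). They contribute $O(M^{-1/2}\nu^{1/2})$.
\item All other blocks have norm at most $C\ell/\hbar^2$, by \eqref{eq:Womega}. They contribute $O(\nu/M)$.
\end{itemize}
All these errors are $O(g)$.

\emph{Three-body terms.} A block $Z$ of degree $s$ now contributes $O(\norm Z_\op N(\nu/N)^{s/2})$. By \eqref{eq:center},
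\[
\Omega_{12}W_{13}=Q_1Q_2\,\Omega_{12}\,P_1W_{13}Q_1 .
\]
Its blocks thus have degree at least three and norm at most $C\ell/\hbar$. They contribute $O(M^{-1/2}\nu^{3/2})$.

The operator $W_{13}\Omega_{12}$ has $Q_2$ on the left and $P_1P_2$ on the right. By \eqref{eq:center}, it vanishes between two factors $P_3$. The following list therefore contains all its nonzero blocks.
\begin{itemize}
\item The block of degree four has norm at most $C\ell/\hbar^2$, by \eqref{eq:Womega}. It contributes $O(\nu^2/M)$.
\item In a block of degree three, a factor $P_1$ or $P_3$ is adjacent to $W_{13}$. Its norm is at most $C\ell/\hbar$, and it contributes $O(M^{-1/2}\nu^{3/2})$.
\item The degree-two block with $P_1Q_2P_3$ on the left and $P_1P_2Q_3$ on the right maps $u\otimes u\otimes\psi$ to $u\otimes\psi'\otimes u$, where
\[
\psi'(X_2)=\iint\omega(X_1,X_2)\overline{K(X_1,X_3)}\,\psi(X_3)\dd X_1\dd X_3 .
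\]
Its norm is at most $\norm\omega_\op\norm K_\op\le C$. It contributes $O(\nu)$.
\item The degree-two block with $P_1Q_2Q_3$ on the left and $P_1P_2P_3$ on the right equals $P_1\otimes|\omega'\rangle\langle u\otimes u|$, where
\[
\omega'(X_2,X_3)=Q_3\int u(X_3)W(X_1,X_3)\overline{u(X_1)}\,\omega(X_1,X_2)\dd X_1 .
\]
Lemma \ref{lem:W}(b) gives $\norm{\omega'}\le C\ell$ and $\norm{\omega'}_\op\le C$. This block contributes $\frac{2(N-\cN)}{N-1}\cA(\omega'_{\rm sym})$, where $\omega'_{\rm sym}$ is the symmetrization of $\omega'$. By Lemma \ref{lem:blocks}(b), that is $O(\nu+\ell\sqrt\nu)$.
\end{itemize}
Each contribution is $O(g)$. This proves \eqref{eq:comm}, and hence \eqref{eq:DM}.

\medskip\noindent\textbf{Step 4: Gronwall estimate.}
Fix $j$. For integers $|\alpha|,|\beta|\le j+2$, set
\[
\norm\psi_{\alpha,\beta}=\norm{(\cN+L)^\alpha(\cN+L+M)^\beta\psi}.
\]
Increase $L_0$, depending on $j$, so that these weights change by at most a factor two when $\cN$ changes by at most three. The operators $\mathcal B$ and $\sD\cM$ have at most seven nonzero diagonals with respect to $\cN$. Hence \eqref{eq:Bsmall} and \eqref{eq:DM} give
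\[
\norm{\mathcal B\psi}_{\alpha,\beta}\le\tfrac12\norm\psi_{\alpha+1,\beta},\qquad\norm{(\sD\cM)\psi}_{\alpha,\beta}\le\frac CM\norm\psi_{\alpha+1,\beta+1}.
\]
The first bound implies, with constants $\frac12$ and $\frac32$,
\[
\norm{\cM\psi}_{\alpha,\beta}\asymp\norm\psi_{\alpha+1,\beta},\qquad\norm{(\cM+M)\psi}_{\alpha,\beta}\asymp\norm\psi_{\alpha,\beta+1}.
\]
In particular, the self-adjoint operator $\cM+M$ is invertible. Let
\[
\Theta=\cM(\cM+M)^{-1},\qquad\text{so that}\qquad\sD\Theta=M(\cM+M)^{-1}(\sD\cM)(\cM+M)^{-1}.
\]
The preceding bounds give
\[
\norm{\Theta\psi}_{\alpha,\beta}\asymp\norm\psi_{\alpha+1,\beta-1},\qquad\norm{(\sD\Theta)\psi}_{\alpha,\beta}\le C\norm\psi_{\alpha+1,\beta-1}.
\]
By the Leibniz rule, $\norm{\sD(\Theta^j)\psi}\le C_j\norm\psi_{j,-j}\le C_j'\norm{\Theta^j\psi}$. Therefore
\[
\ddt\norm{\Theta^j\Psi}^2=2\re\br{\Theta^j\Psi,\sD(\Theta^j)\Psi}\le C_j\norm{\Theta^j\Psi}^2 .
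\]
Since $\cN\Psi_0=0$, we conclude that $\norm{\Psi_t}_{j,-j}\le C_j(L/M)^j$. Finally,
\[
\frac{n+L}{n+L+M}\ge\frac{\min(n,M)}{2M},
\]
which gives the first estimate of the proposition.

\medskip\noindent\textbf{Step 5: parity.}
The operator $H-H_3$ is self-adjoint and preserves the parity of $\cN$. Since $\Psi_0^{\rm odd}=0$, Duhamel's formula gives $\norm{\Psi_t^{\rm odd}}\le\int_0^t\norm{H_3\Psi_s}\dd s$. The second estimate now follows from \eqref{eq:H3}.
\end{proof}

\section{Propagation of Regularity: Proof of Theorem \ref{thm:reg} and Corollary \ref{cor:VP}}\label{sec:reg}

We work in the variables \eqref{eq:symbol}, in which the Hartree and Vlasov equations belong to a single family.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
\textbf{Step 1: estimates uniform in $\hbar$.}
The shears $S_\tau v(q,\eta)=v(q+\tau\eta,\eta)$ form a strongly continuous group of isometries of each $\cH^s$. The equation for $u=\sqrt\gamma$ reads
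\begin{equation}\label{eq:v}
\ii\partial_tv=-\nabla_q\cdot\nabla_\eta v+\phi_\hbar[v]\,v,
\end{equation}
where
\[
\phi_\hbar[v]=\eta\cdot\int_{-1/2}^{1/2}E_\hbar[v](q+\theta\hbar\eta)\dd\theta,\qquad E_\hbar[v]=\nabla V*\int|S_{-\hbar/2}v|^2\dd\eta .
\]
For $\hbar=0$, this is the partial Fourier transform of the equation for $\sqrt f$.

Let $\mathcal X^s=W^{s,\infty}(\R^3)+H^s(\R^3)$. The bilinear map $(v,v')\mapsto\int v\overline{v'}\dd\eta$ is bounded from $\cH^3\times\cH^3$ to $W^{3,1}\cap H^3$. Since $\nabla V\in L^\infty+L^1$,
\begin{equation}\label{eq:E}
\norm{E_\hbar[v]-E_\hbar[v']}_{\mathcal X^3}\le C\big(\norm v_{\cH^3}+\norm{v'}_{\cH^3}\big)\norm{v-v'}_{\cH^3}.
\end{equation}
For $s\ge2$ and $0\le j\le s$, multiplication by $E\in\mathcal X^s$ is bounded on $H^j(\R^3_q;L^2_\eta)$. The same is true for multiplication by $E(q+\tau\eta)$, which is the operator $S_\tau ES_{-\tau}$. Thus, if $\phi$ is built from a field $E$ as above,
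\begin{equation}\label{eq:prod}
\norm{\phi w}_{\cH^3}\le C\norm E_{\mathcal X^3}\norm w_{\cH^4},\qquad
\norm{[\eta^\alpha\partial_q^\beta,\phi]w}\le C\norm E_{\mathcal X^3}\norm w_{\cH^3}
\end{equation}
for $|\alpha|+|\beta|\le3$. In the commutator, one derivative falls on $E$, and this compensates the extra factor $\eta$.

The commutator of $\nabla_q\cdot\nabla_\eta$ with $\eta^\alpha$ replaces a factor $\eta$ by a $q$-derivative. Energy estimates therefore give
\[
\ddt\norm v_{\cH^3}\le C\big(1+\norm v_{\cH^3}^2\big)\norm v_{\cH^3}.
\]
By the standard iteration, these bounds give a solution in $\cH^3$ on a time interval independent of $\hbar$. It can be continued as long as its $\cH^3$ norm stays finite.

\medskip\noindent\textbf{Step 2: fixed $\hbar$.}
Now write $\phi=\hbar^{-1}(\Phi(x)-\Phi(y))$. For $s\le3$,
\[
\ddt\norm v_{\cH^s}\le C\norm v_{\cH^s}+C\hbar^{-1}\sum_{j=1}^s\norm{\nabla^j\Phi}_{L^\infty}\norm v_{\cH^{s-j}}.
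\]
Energy conservation and Hardy's inequality bound $\norm{\nabla_xu}$, and hence $\norm{\nabla\Phi}_{L^\infty}$. Hardy's inequality also gives
\[
\norm{\nabla^2\Phi}_{L^\infty}\le C\norm v_{\cH^2}\norm v_{\cH^1},\qquad
\norm{\nabla^3\Phi}_{L^\infty}\le C\big(\norm v_{\cH^3}\norm v_{\cH^1}+\norm v_{\cH^2}^2\big).
\]
For $s=1,2,3$ in turn, the differential inequality is thus linear in $\norm v_{\cH^s}$. This completes the proof of (i).

\medskip\noindent\textbf{Step 3: comparison with the Vlasov solution.}
Let $v^0\in C([0,T];\cH^4)$ correspond to $\sqrt f$, and let $w=v-v^0$. Then
\[
\ii\partial_tw=-\nabla_q\cdot\nabla_\eta w+\phi_\hbar[v]w+\big(\phi_\hbar[v]-\phi_\hbar[v^0]\big)v^0+\big(\phi_\hbar[v^0]-\phi_0[v^0]\big)v^0 .
\]
The last term tends to zero in $\cH^3$, uniformly in $t$. This follows from \eqref{eq:E}, \eqref{eq:prod}, the strong continuity of the shears, and the compactness of $\{v^0_t\}$ in $\cH^4$. Using \eqref{eq:E} and \eqref{eq:prod} for the other terms, we get
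\[
\ddt\norm w_{\cH^3}\le C\big(1+\norm w_{\cH^3}^2\big)\norm w_{\cH^3}+o(1)\qquad(\hbar\to0).
\]
Since $w_0\to0$ in $\cH^3$, Gronwall's lemma and a continuity argument prove (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:VP}]
For either sign and nonnegative $C^1_c$ data, the Vlasov--Poisson equation has a global classical solution, with compact support on bounded time intervals \cite{Pfa}. For smooth data, the usual Schauder bootstrap shows that the characteristic flow is smooth. Since $\sqrt f$ is transported by this flow, $f$ is regular on every $[0,T]$.

Theorem \ref{thm:reg}(ii) and \eqref{eq:trace2} now give $\norm{\Gamma_t^{N:k}-\gamma_t^{\otimes k}}_1\to0$. Let $\varphi\in\mathscr S(\R^{6k})$. Its Weyl quantization $\mathrm{Op}_\hbar(\varphi)$ is bounded uniformly in $\hbar$. On $L^2$ symbols it acts by the Moyal product with $\varphi$, which converges strongly to multiplication by $\varphi$. Hence
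\[
\tr\big(\mathrm{Op}_\hbar(\varphi)\Gamma_t^{N:k}\big)=\br{u_t^{\otimes k},\mathrm{Op}_\hbar(\varphi)u_t^{\otimes k}}+o(1)\longrightarrow\int\varphi\,f_t^{\otimes k}.\qedhere
\]
\end{proof}

\section{Regular Potentials: Proof of Theorem \ref{thm:smooth}}\label{sec:smooth}

We use the following estimate, which is what the argument of \cite[Section 3.4]{GLW} proves for the potential $\hbar^{-1}V$. Let $V$ be bounded, let $\gamma_0$ be faithful with finite entropy, and suppose that
\[
\kappa:=\hbar^{-1}\sup_{t\le T}\sup_{y}\norm{[\log\gamma_t,V(\cdot-y)]}_\op<\infty .
\]
Then \eqref{eq:GLW} holds with $C=e^{64\kappa T}$. The commutator hypotheses of \cite{GLW} serve only to bound $\kappa$, since the kinetic energy drops out of the entropy identity in the interaction picture.

\begin{proof}
Let $U_t$ be the Hartree propagator and $x(t)=U_t^*xU_t$. Then
\begin{equation}\label{eq:Newton}
x(t)=x+tp-\int_0^t(t-\tau)\nabla\Phi_\tau(x(\tau))\dd\tau .
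\end{equation}
Fix $s\in\R$. Put $\alpha(Z)=\gamma_0^{\ii s}Z\gamma_0^{-\ii s}$ and $e(t)=\sum_j\norm{\alpha(x_j(t))-x_j(t)}_\op$. This is finite by \eqref{eq:modular} and \eqref{eq:Newton}. Duhamel's formula gives
\begin{equation}\label{eq:exp}
\norm{\alpha(e^{\ii\xi\cdot x(t)})-e^{\ii\xi\cdot x(t)}}_\op\le|\xi|\,e(t).
\end{equation}
The Fourier measure of $\Phi_\tau$ is dominated by $|\mu|$. Inserting \eqref{eq:exp} into \eqref{eq:Newton}, we obtain
\[
e(t)\le C\hbar|s|+C\int_0^te(\tau)\dd\tau ,
\]
and so $e(t)\le C\hbar|s|$ on $[0,T]$. Using \eqref{eq:exp} once more,
\[
\norm{\alpha\big(V(x(t)-y)\big)-V(x(t)-y)}_\op\le C\hbar|s| .
\]
Divide by $|s|$, let $s\to0$, and conjugate by $U_t$. This shows that $\kappa\le C$, independently of $\hbar$.
\end{proof}

\end{document}
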